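# Structure Adaptive Regression with an Arbitrary Denoiser

Claude

*Autonomous unpublished manuscript*

## Abstract

External information on the predictors can improve high-dimensional regression, but exact risk results are available only for procedures that use it through a convex penalty or a regular, usually Lipschitz, thresholding rule. In the normal means model there is no such restriction. We show that, for Gaussian designs with known covariance, every normal means procedure can be converted into a regression estimator that attains the risk predicted by its state evolution equation. The procedure may be discontinuous, non-separable, randomized, or trained on its own input. The guarantee is non-asymptotic, holds for every fixed coefficient vector, and has constants free of the number of predictors. The construction replaces the Onsager correction of approximate message passing by a residual computed on a small holdout sample. We also prove a converse: no algorithm that uses the procedure as a black box can guarantee a smaller risk, even with unlimited computation and exponentially many calls. As an application, a single estimator attains the state evolution risk of the best Elastic-Net weights under group, ordered, graph or covariate-dependent structure, without knowing those weights.

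## 1 Introduction

In genomic studies the predictors are rarely anonymous. They belong to pathways, are measured by different assays, and carry annotations and scores from earlier experiments. Such information may say a great deal about the regression coefficients or nothing at all, and the analyst seldom knows which.

A common approach turns this information into penalty weights (Tay et al., 2020; Velten and Huber, 2021). Pramanik and Zhang (2020) proposed the Structure Adaptive Elastic-Net (SA-Enet), which learns the weights under group, covariate-dependent, ordered or graph constraints. For the first two structures they described its risk through the state evolution of approximate message passing (AMP), with the learned weights replaced by their limits. The analysis rests on the Elastic-Net thresholding rule being Lipschitz.

Much more is possible in the normal means model, where the coefficients are observed directly in Gaussian noise. There one can estimate a prior nonparametrically (Jiang and Zhang, 2009), screen on an auxiliary sequence (Banerjee et al., 2020), or train an arbitrary learner on the side information (Ignatiadis and Wager, 2019). We call any such procedure a *denoiser*. This raises the question of whether every denoiser has a counterpart in regression, and at what cost in risk.

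Donoho, Johnstone and Montanari (2013) and Metzler, Maleki and Baraniuk (2016) proposed an answer. A denoiser with risk $r(\tau)$ at noise level $\tau$ should give a regression estimator whose prediction error solves $\tau^2=\sigma^2+r(\tau)$. This has been proved under convexity or Lipschitz conditions, which exclude, or are hard to verify for, rules that select a model or fit themselves to the data.

We prove that this prediction error is attainable for every denoiser. The only hypothesis concerns the denoiser's performance in the normal means model at the true coefficient vector. There is no condition on the sparsity, on the empirical distribution of the coefficients, or on the ratio of the sample size to the dimension. The estimator comes from a new iteration that needs no derivatives. Its iterates lie within a dimension-free number of noise standard deviations of exact normal means observations.

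A second contribution is a matching lower bound for black-box methods. Together the two results identify the state evolution fixed point as the exact limit of what a denoiser's risk curve can guarantee in regression. They also show that the relation between the side information and the coefficients can be learned at negligible cost, whenever the number of candidate relations is $e^{o(n)}$.

Section 2 defines the estimator and gives examples of structural information. Section 3 reviews existing theory and states the main theorems. Section 4 applies them to side information, and Section 5 concludes. Proofs are in the appendix.

## 2 Methodology

### 2.1 Setup

We observe $n$ independent samples from

$$y_i=x_i^\top\beta_0+\sigma g_i,\qquad x_i\sim N(0,\Sigma),\quad g_i\sim N(0,1),\tag{2.1}$$

with $g_i$ independent of $x_i$. The vector $\beta_0\in\mathbb R^p$ and the noise level $\sigma>0$ are unknown, and $\Sigma$ is known and positive definite. Each predictor $j$ has fixed side information $u_j$. The prediction error of $b\in\mathbb R^p$ is

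$$\mathrm{PE}(b)=\sigma^2+(b-\beta_0)^\top\Sigma(b-\beta_0),\qquad\text{and we put }\tau_0^2=\mathrm{PE}(0).$$

The corresponding *location model* at noise level $\tau$ is

$$z=\beta_0+\tau n^{-1/2}\,\Sigma^{-1/2}\xi,\qquad \xi\sim N(0,I_p).\tag{2.2}$$

Replacing $x_i$ by $\Sigma^{-1/2}x_i$ and $\beta_0$ by $\Sigma^{1/2}\beta_0$ turns both models into the case $\Sigma=I_p$. As our denoisers are arbitrary, this loses nothing, and we take $\Sigma=I_p$ from now on. Multiplying $\beta_0$ by $\sqrt n$ gives the scaling used by Pramanik and Zhang (2020).

### 2.2 Denoisers and their state evolution

A denoiser is a jointly measurable, possibly randomized map $(z,\tau)\mapsto\eta(z,\tau)\in\mathbb R^p$. It may depend on $u_1,\dots,u_p$ in any way. Its risk at $\beta_0$ is

$$r(\tau)=\mathbb E\,\|\eta(\beta_0+\tau\xi/\sqrt n,\tau)-\beta_0\|^2 .$$

The *state evolution* is the recursion

$$\tau_{t+1}^2=\sigma^2+r(\tau_t),\tag{2.3}$$

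started at $\tau_0$. It moves downward as long as $\sigma^2+r(\tau)<\tau^2$. Our goal is an estimator whose prediction error is as small as the first level at which this inequality fails.

### 2.3 Message passing with a holdout correction

#### 2.3.1 Notation

We write $\|\cdot\|$ for the Euclidean and operator norms and $a_+=\max(a,0)$. Triangular factors in QR decompositions have positive diagonals, and their rows and columns are numbered from zero. The *main block* $(X,y)$ has $N$ rows, and a disjoint *holdout block* $(X',y')$ has $m$ rows.

Given linearly independent *proposals* $b_1,\dots,b_t\in\mathbb R^p$, let $B_t$ be their span, with $B_0=\{0\}$. Let $\hat\beta_t$ minimize $\|y'-X'b\|$ over $b\in B_t$.

#### 2.3.2 Motivation

AMP adds $X^\top$ times a residual to the current estimate and treats the sum as an observation from (2.2). The training residual cannot be used as it stands, because the estimate has been fitted to it. AMP repairs this with the Onsager term, which involves the divergence of the denoiser.

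The holdout residual has not been overfitted, but it lies in the wrong space. We move it to the right one. Form the QR decompositions

$$[\,y,Xb_1,\dots,Xb_t\,]=QR,\qquad m^{-1/2}[\,y',X'b_1,\dots,X'b_t\,]=Q'R',\tag{2.4}$$

and identify the columns of $Q'$ with the columns $q_0,\dots,q_t$ of $Q$. This gives the effective observation

$$\hat\beta_t+(Nm)^{-1/2}X^\top QQ'^\top(y'-X'\hat\beta_t).\tag{2.5}$$

Its noise level depends on the data, so we use a version whose noise level is fixed in advance.

#### 2.3.3 Estimator and algorithm

For $0\le r\le t$, define

$$c_r=(R'^{-1})_{0r},\qquad v_r=\sum_{i=1}^r(R'^{-1})_{ir}\,b_i,\qquad o_r=X^\top q_r-\sqrt N\,v_r,\qquad S_r=N\sum_{i=0}^r c_i^2,\tag{2.6}$$

with $S_{-1}=0$. These quantities do not change when further proposals are added. The number $S_t$ is the precision, or inverse noise variance, available after $t$ proposals.

For a target precision $s_t>0$, put

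$$a_r=\sqrt N c_r\min\Big\{1,\frac{(s_t-S_{r-1})_+}{Nc_r^2}\Big\},\qquad z_t=\frac1{s_t}\Big\{\sum_{r=0}^t a_ro_r+\Big(s_t-\sum_{r=0}^t a_r^2\Big)^{1/2}\zeta_t\Big\}.\tag{2.7}$$

Here $a_r=0$ if $c_r=0$, and $\zeta_t\sim N(0,I_p)$ is drawn afresh. By construction,

$$\sum_r a_r^2\le\sum_r a_r\sqrt N c_r=\min(s_t,S_t).\tag{2.8}$$

When $s_t=S_t$, the vector $z_t$ equals (2.5); see Step 1 of Appendix A.

**Algorithm 1.** The inputs are a denoiser $\eta$, a tolerance $\epsilon\in(0,1/2]$, and positive integers $T\le p$ and $M$.

1. **Split.** Put $\gamma=\epsilon/10$. Set aside a holdout block of $m=\lceil\gamma n\rceil$ rows and $T$ validation blocks of $\ell=\lceil\gamma n/T\rceil$ rows each. The remaining $N$ rows form the main block.
2. **Iterations $t=0,\dots,T-1$.**
   - **Update the observation.** Set $s_t=S_0(1+\gamma)^t$ and $\hat\tau_t^2=(1+\gamma)n/s_t$. Compute $z_t$ from (2.7).
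   - **Denoise.** Compute $M$ candidates $\eta\big(z_t+\sqrt{\gamma/s_t}\,\zeta_{t,i},\hat\tau_t\big)$, with independent $\zeta_{t,i}\sim N(0,I_p)$.
   - **Select.** Let $b_{t+1}$ be the candidate with the least squared error on a validation block not used before. If it lies in $B_t$, replace it by the first coordinate vector outside $B_t$.
3. **Output** $\hat\beta=\hat\beta_T$.

The algorithm uses neither $\sigma$ nor the risk curve $r$. It multiplies by the main block $O(T)$ times.

#### 2.3.4 Structural information

Structure enters only through the denoiser. To connect with the SA-Enet, consider the weighted Elastic-Net rules

$$f_{w,c}(z,\tau)_j=c\,\operatorname{sgn}(z_j)\big(|z_j|-w_j\tau/\sqrt n\big)_+,\qquad w_j\ge0,\quad 0\le c\le1.\tag{2.9}$$

Each structure defines a finite library $\mathcal F$ of such rules. Below, $c$ and the free parameters of $w$ range over grids with $L$ points.

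**Group structure.** The weights are constant on each of $J$ groups, so $|\mathcal F|\le L^{J+1}$.

**Covariate-dependent structure.** Here $\log w_j=\rho_0+u_j^\top\rho_1$ with $u_j\in\mathbb R^d$, so $|\mathcal F|\le L^{d+2}$.

**Ordered structure.** Here $w_1\le\dots\le w_p$, so $|\mathcal F|\le L(p+1)^L$.

**Graph structure.** The weights change across at most $J$ edges of a connected graph. Counting along a spanning tree gives $|\mathcal F|\le p^JL^{J+2}$.

Any finite library of deterministic denoisers defines a single denoiser $\eta_{\mathcal F}$ by data fission (Leiner et al., 2025). Draw $\zeta\sim N(0,I_p)$ and set

$$z^{(1)}=z+\tau\sqrt{\epsilon/n}\,\zeta,\qquad z^{(2)}=z-\tau\zeta/\sqrt{\epsilon n}.\tag{2.10}$$

Then $\eta_{\mathcal F}(z,\tau)$ is the vector closest to $z^{(2)}$ among the vectors $f(z^{(1)},\tau\sqrt{1+\epsilon})$, $f\in\mathcal F$.

For fixed $c$, this least squares fit separates over groups. For ordered weights and for trees it is a dynamic program. In these cases it takes polynomial time, however large $\mathcal F$ is. The map $\eta_{\mathcal F}$ is in general discontinuous and non-separable.

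## 3 State evolution without regularity conditions

We first review what is known. Bayati and Montanari (2011) proved state evolution for separable Lipschitz denoisers. Berthier, Montanari and Nguyen (2020) extended it to non-separable denoisers that are uniformly Lipschitz. Finite-sample versions, again under regularity conditions, are due to Rush and Venkataramanan (2018), Li and Wei (2022) and Reeves (2025).

For convex penalties, the link between denoising risk and sample size follows from Amelunxen et al. (2014) and Oymak and Hassibi (2016). Vilucchio et al. (2025) treat weakly convex penalties under a stability condition. Oymak, Recht and Soltanolkotabi (2018) allow projections onto nonconvex sets, at the price of a constant factor in the sample size. Fan et al. (2026) estimate an unknown i.i.d. prior under general designs, which is a different goal from transferring a given procedure.

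Our proofs borrow three devices.

- Conditioning a Gaussian matrix on adaptive queries is due to Bolthausen (2014) and Bayati and Montanari (2011); see Lu (2021) for an exact finite-sample form.
- Orthogonalized iterates appear in Montanari and Wu (2024).
- Adding noise to make an arbitrary rule stable is the idea of randomized smoothing (Cohen et al., 2019).

To our knowledge, the holdout correction (2.5) and the theorems below are new.

### 3.1 A finite-sample representation

The first theorem holds for any way of choosing the proposals.

**Theorem 3.1.** *Let $1\le T\le p$, $\alpha\in(0,1)$ and $\Lambda=T+1+\log(1/\alpha)$. Assume the following.*

- *(A1) **Gaussian data.** The samples follow (2.1).*
- *(A2) **Block sizes.** $324\Lambda\le m\le N$.*
- *(A3) **Target precisions.** Each $s_t$ is a positive function of $y'$.*
- *(A4) **Adaptive proposals.** The vectors $b_1,\dots,b_T$ are linearly independent. Each $b_{t+1}$ is a measurable function of $y$, $y'$, $(z_i,X^\top q_i)_{0\le i\le t}$, $(Xb_i,X'b_i)_{1\le i\le t}$, and extra randomness independent of the two blocks and of $\zeta_0,\zeta_1,\dots$.*

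*Put $\kappa=9\sqrt{\Lambda/m}$ and $D=27\sqrt{\Lambda N/m}$. On an extension of the probability space there are an event $\Omega$ with $\mathbb P(\Omega)\ge1-\alpha$ and vectors $\xi^{(t)}$, each exactly $N(0,I_p)$ given $y'$, such that the following hold for all $t\le T$.*

*(a) On $\Omega$,*
$$(1-\kappa)^2\,\mathrm{PE}(\hat\beta_t)\le N/S_t\le(1+\kappa)^2\min_{b\in B_t}\mathrm{PE}(b).$$

*(b) On $\Omega\cap\{s_t\le S_t\}$,*
$$\big\|z_t-\beta_0-\xi^{(t)}/\sqrt{s_t}\big\|\le D/\sqrt{s_t}.$$

*(c) Let $\gamma>0$, and let $\zeta\sim N(0,I_p)$ be independent of the two blocks and of all the randomness used to form $z_t$. Suppose that $f_s:\mathbb R^p\to[0,1]$ is jointly measurable, with $\mathbb E f_s\big(\beta_0+\sqrt{(1+\gamma)/s}\,\xi\big)\le\varrho$ for all $s$. Then*
$$\mathbb E\Big[\mathbf 1_{\Omega\cap\{s_t\le S_t\}}\,f_{s_t}\big(z_t+\sqrt{\gamma/s_t}\,\zeta\big)\Big]\le\sqrt\varrho\,\exp\{D^2/(2\gamma)\}.$$

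**Remark 3.1.** Part (a) says that the available precision is about $N$ divided by the best prediction error found so far, which is the content of (2.3). In part (b), the Gaussian noise has norm about $\sqrt{p/s_t}$, while $D$ does not depend on $p$.

**Remark 3.2.** Part (c) is a contiguity statement. Fix $T$, $\gamma$ and $N/m$. An event whose probability vanishes in the location model, uniformly in the noise level, also has vanishing probability for the simulated observation, at any target precision that has been reached. This applies to tests and selection rules as well as to estimators. An example is the event that a covariate-weighted multiple testing procedure exceeds a given false discovery proportion.

### 3.2 Risk of the estimator

**Theorem 3.2.** *There are absolute constants $C_1,C_2$ with the following property. Let $\epsilon\in(0,1/2]$, $\alpha,\varrho\in(0,1)$ and $\tau_*>0$. Assume (A1) and*

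- *(A5) **Progress in the location model.** For every $\tau$ with $\tau_*^2\le\tau^2\le2\tau_0^2$,*
$$\mathbb P\Big\{\mathrm{PE}\big(\eta(\beta_0+\tau\xi/\sqrt n,\tau)\big)\le(1-\epsilon)\tau^2\Big\}\ge\varrho .$$

*Let $1\le T\le p$ satisfy $T>11\epsilon^{-1}\log(2\tau_0^2/\tau_*^2)$, and put $\Lambda=T+1+\log\{1/(\alpha\varrho)\}$. If $n\ge C_2T\Lambda/\epsilon^5$, then Algorithm 1 with $M=\lceil\exp(C_1\Lambda/\epsilon^2)\rceil$ satisfies*

$$\mathbb P\big\{\mathrm{PE}(\hat\beta)\le\tau_*^2\big\}\ge1-4\alpha .$$

*If $\varrho\ge1-\exp(-C_1\Lambda/\epsilon^2)$, the same conclusion holds with $M=1$.*

**Remark 3.3.** By Markov's inequality, (A5) holds with $\varrho=\epsilon$ whenever

$$\sigma^2+r(\tau)\le(1-2\epsilon)\tau^2\qquad\text{for }\tau_*^2\le\tau^2\le2\tau_0^2.\tag{3.1}$$

So a bound on the expected loss suffices, and the loss need not concentrate. Up to the slack $\epsilon$, the estimator reaches the largest fixed point of (2.3).

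**Remark 3.4.** The number of calls to $\eta$ depends on neither $n$ nor $p$. For fixed $\epsilon$ and the smallest admissible $T$, it is polynomial in $\tau_0/\tau_*$, $1/\alpha$ and $1/\varrho$. When the loss of the denoiser concentrates well, one call per iteration is enough.

The theorem gives the sufficiency part of the formula of Donoho, Johnstone and Montanari (2013) for every denoiser and every signal class.

**Corollary 3.1.** *Let $\Theta\subset\mathbb R^p$ be arbitrary. Suppose that $r(\tau)\le\mathfrak M\tau^2/n$ for all $\beta_0\in\Theta$ and $\tau>0$, where $\mathfrak M<(1-2\epsilon)n$. Then, for every $\beta_0\in\Theta$, Theorem 3.2 applies with $\varrho=\epsilon$ and*

$$\tau_*^2=\frac{\sigma^2}{1-2\epsilon-\mathfrak M/n}.$$

This is immediate from (3.1). Noiseless data are covered by adding a little noise to the responses. For fixed $\epsilon$, any polynomially small relative error is then reached with polynomially many calls.

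### 3.3 Optimality among black-box methods

A *black-box algorithm* sees the full data, may compute without limit, and may evaluate $\eta$ at adaptively chosen points. It has no other access to $\eta$.

**Theorem 3.3.** *Let $n=\delta p$, with $\delta>0$ and $\sigma>0$ fixed. Let $\bar r:(0,\infty)\to(0,\infty)$ be such that $1/\bar r(\tau)-\delta/\tau^2$ is positive and nonincreasing in $\tau$. Suppose that*

$$\sigma^2+\bar r(\tau_\circ)>\tau_\circ^2$$

*for some $\tau_\circ>0$. Then there are $c>0$ and random pairs $(\beta_0,\eta)$ with the following properties as $p\to\infty$.*

*(a) With probability tending to one, the pair satisfies, for every $\tau>0$,*
$$\mathbb P_\xi\big\{\|\eta(\beta_0+\tau\xi/\sqrt n,\tau)-\beta_0\|^2\le\bar r(\tau)\big\}\ge1/4.$$

*(b) Every black-box algorithm making at most $e^{cp}$ calls has prediction error greater than $\tau_\circ^2$ with probability tending to one.*

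**Remark 3.5.** Theorems 3.2 and 3.3 fit together. If $\sigma^2+\bar r(\tau)$ stays below $(1-\epsilon)\tau^2$ for all $\tau\ge\tau_*$, a bounded number of calls achieves prediction error $\tau_*^2$. If it exceeds $\tau^2$ at a single level, then $e^{cp}$ calls cannot guarantee passing that level.

The monotonicity condition holds for the Bayes risk curve of every nondegenerate scalar prior with finite variance. Indeed, the derivative of the minimum mean squared error in the precision is at most minus its square (Guo et al., 2011).

**Remark 3.6.** Celentano, Montanari and Wu (2020) bound the risk of first-order methods, which have restricted access to the design. Theorem 3.3 restricts access to the denoiser instead. It is a worst-case statement over denoisers with a given risk bound, and it does not assert computational hardness for any particular prior.

## 4 Learning the structure from the data

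We now apply Theorem 3.2 to the denoiser $\eta_{\mathcal F}$ of Section 2.3.4. Write $r_f$ for the risk curve of $f\in\mathcal F$.

**Corollary 4.1.** *Let $\epsilon<1/5$ and $\log(2|\mathcal F|)\le\epsilon^3n/64$. Suppose that*

$$\sigma^2+\min_{f\in\mathcal F}r_f(\tau)\le(1-5\epsilon)\tau^2\qquad\text{for }\tau_*^2\le\tau^2\le3\tau_0^2 .$$

*Then $\eta_{\mathcal F}$ satisfies (A5) with $\varrho=\epsilon/2$, and Theorem 3.2 applies.*

The best rule may differ from one noise level to another. Enlarging the library can only lower the minimum, so uninformative side information does no harm as long as the library also contains the rules that ignore it.

### 4.1 The best Elastic-Net weights

Let $\tau_{w,c}^2(n)$ be the solution of $\tau^2=\sigma^2+r_{f_{w,c}}(\tau)$ at sample size $n$, or $\infty$ if there is none. The solution is unique, as shown in Appendix D. This is the finite-sample form of the fixed point equation that Pramanik and Zhang (2020) use for each stage of the SA-Enet.

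**Corollary 4.2.** *Let $\mathcal F$ be a library of rules (2.9), with $\epsilon<1/5$ and $\log(2|\mathcal F|)\le\epsilon^3n/64$. Theorem 3.2 applies to $\eta_{\mathcal F}$, with $\varrho=\epsilon/2$, for each of the following values of $\tau_*$.*

*(a) $\displaystyle\tau_*^2=(1-5\epsilon)^{-1}\min_{f_{w,c}\in\mathcal F}\tau_{w,c}^2\big((1-5\epsilon)n\big)$, provided this is finite.*

*(b) $\tau_*^2=\sigma^2/(1-5\epsilon-\mathfrak M/n)$, provided $\mathfrak M<(1-5\epsilon)n$. Here $\mathcal F$ contains $f_{w,1}$ with $w_j^2=2\log(1/\pi_j)$ for some $\pi_j\in(0,1]$, and*
$$\mathfrak M=\sum_{j=1}^p\pi_j+\sum_{j:\beta_{0j}\ne0}\big\{1+2\log(1/\pi_j)\big\}.$$

Part (a) says that the estimator does as well as an oracle that knows $\beta_0$ and chooses the best weights in the library. Part (b) gives the value of the side information in samples. With $k$ signals, the usual term $2k\log(p/k)$ is replaced by $2\sum_{j:\beta_{0j}\ne0}\log(1/\pi_j)$, for the best inclusion probabilities $\pi$ that the structure allows. The sample size may be too small for the unweighted Lasso to recover the signal.

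### 4.2 Beyond penalty weights

A richer library reaches the risk of AMP with the Bayes denoiser. Suppose that $n/p\to\delta\in(0,\infty)$, that $\sigma$ is fixed, and that $u_j\in\mathbb R^d$. Suppose also that the empirical law of $(u_j,\sqrt n\beta_{0j})$ converges weakly to the law of $(U,\mathsf B)$, with $n\|\beta_0\|^2/p\to\mathbb E\mathsf B^2<\infty$. With $Z\sim N(0,1)$ independent of $(U,\mathsf B)$, define

$$\mathrm{mmse}(\tau)=\mathbb E\big(\mathsf B-\mathbb E[\mathsf B\mid U,\mathsf B+\tau Z]\big)^2,\qquad \tau_{\rm Bayes}=\sup\big\{\tau:\sigma^2+\mathrm{mmse}(\tau)/\delta\ge\tau^2\big\}.$$

**Corollary 4.3.** *There is a polynomial-time estimator, depending neither on $\sigma$ nor on the law of $(U,\mathsf B)$, such that $\mathrm{PE}(\hat\beta)\le\tau_{\rm Bayes}^2+o_{\mathbb P}(1)$.*

No parametric or smooth relation between $U$ and $\mathsf B$ is assumed. The limit is the benchmark for first-order methods that know the law (Celentano, Montanari and Wu, 2020).

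## 5 Conclusion

Under a Gaussian design with known covariance, using side information in regression reduces to using it in the location model. Any procedure for the location model can be carried over at its state evolution risk, and its risk curve alone guarantees nothing better. Methods can therefore be designed and analyzed in the location model, with no concern for convexity, continuity or reuse of the data.

The results have limits. They concern Algorithm 1, and not the original AMP iteration or the SA-Enet itself. They control the prediction error up to a factor $1+O(\epsilon)$, so they describe $\|\hat\beta-\beta_0\|^2$ sharply only when it is not negligible next to $\sigma^2$. The constants in our proofs are very large, and we have not studied the algorithm numerically. Non-Gaussian data and unknown covariance are not covered.

## Appendix

We use four standard facts; see Muirhead (1982), Laurent and Massart (2000) and Ledoux (2001).

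- **(F1)** If $F$ is 1-Lipschitz and $\xi$ is standard Gaussian, then $\mathbb P\{F(\xi)-\mathbb EF(\xi)\ge x\}\le e^{-x^2/2}$ and $\operatorname{Var}F(\xi)\le1$. A $K\times K$ standard Gaussian matrix has expected operator norm at most $2\sqrt K$.
- **(F2)** The triangular QR factor of an $m\times K$ standard Gaussian matrix, $K\le m$, has independent entries. They are $N(0,1)$ above the diagonal and $\chi_{m-r}$ in position $(r,r)$.
- **(F3)** If a closed set $H$ has standard Gaussian measure at least $a$, then $\operatorname{dist}(\xi,H)\le\sqrt{2\log(1/a)}+\sqrt{2\log(1/a')}$ with probability at least $1-a'$.
- **(F4)** For $0<\gamma<1$, $\mathbb P\{|\chi^2_\ell/\ell-1|>\gamma\}\le2e^{-\ell\gamma^2/8}$. For $V\succeq0$, $\mathbb P\{\xi^\top V\xi\le\operatorname{tr}V-x\}\le\exp\{-x^2/(4\operatorname{tr}V^2)\}$.

## A Proof of Theorem 3.1

### A.1 Two lemmas

**Lemma A.1.** *Let $G$ be an $N\times d$ standard Gaussian matrix, let $\omega$ be independent of $G$, and let $T<\min(N,d)$. Let $e_0,\dots,e_T$ be orthonormal, and let $q_0,\dots,q_T$ be the Gram–Schmidt sequence of $Ge_0,\dots,Ge_T$. Suppose that each $e_r$ is a function of $\omega$ and $(Ge_i,G^\top q_i)_{i<r}$.*

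*Let $\Gamma_{ir}$, $0\le i\le r\le T$, be further independent $N(0,1)$ variables. Let $\mathcal G_r$ be generated by $\omega$ and $(Ge_i,G^\top q_i,\Gamma_{\cdot i})_{i\le r}$. Then*

$$G^\top q_r=\chi_re_r-\sum_{i\le r}\Gamma_{ir}e_i+\xi_r,\tag{A.1}$$

*where $\chi_r$ and $\xi_r$ are $\mathcal G_r$-measurable. Given $\mathcal G_{r-1}$, the variable $\chi_r$ has the chi law with $N-r$ degrees of freedom, and $\xi_r\sim N(0,I_d)$.*

*Proof.* Let $\mathcal E_r$ and $\mathcal Q_r$ be the spans of $e_0,\dots,e_r$ and $q_0,\dots,q_r$. We show by induction that, given $\mathcal G_{r-1}$, the block of $G$ on $\mathcal Q_{r-1}^\perp\times\mathcal E_{r-1}^\perp$ is standard Gaussian. This is clear for $r=0$.

The vector $e_r\in\mathcal E_{r-1}^\perp$ is $\mathcal G_{r-1}$-measurable. So is the component of $Ge_r$ in $\mathcal Q_{r-1}$, because $\langle q_i,Ge_r\rangle=\langle G^\top q_i,e_r\rangle$. The other component of $Ge_r$ is one column of the Gaussian block. It equals $\chi_rq_r$, where $\chi_r$ has the stated law.

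The columns of the block on $\mathcal E_r^\perp$ are independent of this column. Hence the projection of $G^\top q_r$ on $\mathcal E_r^\perp$ is standard Gaussian. The block on $\mathcal Q_r^\perp\times\mathcal E_r^\perp$ is standard Gaussian and independent of both. This closes the induction.

Finally, $\langle G^\top q_r,e_i\rangle=0$ for $i<r$, because $Ge_i\in\mathcal Q_{r-1}$, and $\langle G^\top q_r,e_r\rangle=\chi_r$. Define $\xi_r$ as the projection of $G^\top q_r$ on $\mathcal E_r^\perp$ plus $\sum_{i\le r}\Gamma_{ir}e_i$. Then (A.1) holds. ∎

**Lemma A.2.** *Let $f:\mathbb R^p\to[0,1]$ be measurable, and put $h(v)=\mathbb Ef(v+\sqrt\gamma\zeta)$ with $\zeta\sim N(0,I_p)$. Then $h$ is continuous, and for all $v,v'$,*

$$h(v')^2\le h(v)\exp\{\|v-v'\|^2/\gamma\}.$$

*Proof.* A Gaussian convolution of a bounded function is continuous. The likelihood ratio of $N(v',\gamma I)$ to $N(v,\gamma I)$ has second moment $\exp\{\|v-v'\|^2/\gamma\}$. Apply the Cauchy–Schwarz inequality and $f^2\le f$. ∎

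### A.2 Proof of the theorem

Put $\theta=(\beta_0,\sigma)\in\mathbb R^{p+1}$ and identify $b\in\mathbb R^p$ with $(b,0)$, so that $\mathrm{PE}(b)=\|\theta-b\|^2$. Append the noise variables $g_i$ to $X$ and to $X'$ as a last column. This gives independent standard Gaussian matrices $G$ and $G'$, with

$$y=G\theta,\qquad Xb=Gb,\qquad y'=G'\theta,\qquad X'b=G'b.$$

Since $\sigma>0$, the matrix $A=[\theta,b_1,\dots,b_T]$ has full column rank. Let $E=[e_0,\dots,e_T]$ be its Gram–Schmidt basis. Then $GA$ and $GE$ have the same Gram–Schmidt basis $Q$, and $G'A$ and $G'E$ have the same basis $Q'$. Write

$$m^{-1/2}G'E=Q'H,$$

with $H$ upper triangular.

**Step 1: the holdout identities.** With $R'$ taken at $t=T$, we have $m^{-1/2}G'AR'^{-1}=Q'$. It follows that $AR'^{-1}=EH^{-1}$. By (2.6), column $r$ of this matrix is

$$\hat e_r=c_r\theta+v_r .$$

The vectors $\theta-b$ with $b\in B_t$ are exactly the combinations $\sum_{r\le t}x_r\hat e_r$ with $\sum_{r\le t}x_rc_r=1$. For such a vector, $\|y'-X'b\|^2/m=\|x\|^2$. The minimum is attained at $x=c/\|c\|^2$, where $c=(c_0,\dots,c_t)$. Therefore

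$$\frac{\|y'-X'\hat\beta_t\|^2}{m}=\frac N{S_t},\qquad \hat\beta_t=-\frac{\sum_{r\le t}c_rv_r}{\|c\|^2},\qquad y'-X'\hat\beta_t=\frac{\sqrt m\sum_{r\le t}c_rq'_r}{\|c\|^2},\tag{A.2}$$

where $q'_r$ is column $r$ of $Q'$. If $s_t=S_t$, then $a_r=\sqrt Nc_r$, and (A.2) shows that (2.7) reduces to (2.5).

**Step 2: the decomposition.** Apply Lemma A.1 to $G$, with $\omega$ consisting of $G'$, all the $\zeta_t$, and the extra randomness. Its hypothesis holds by (A4). Subtracting $\sqrt Nv_r=\sqrt N(\hat e_r-c_r\theta)$ from (A.1) gives

$$G^\top q_r-\sqrt Nv_r=\sqrt Nc_r\theta+\xi_r+d_r,\qquad [d_0,\dots,d_T]=E\big(\operatorname{diag}(\chi_r)-\Gamma-\sqrt NH^{-1}\big).$$

Here $\Gamma$ is the upper triangular matrix with entries $\Gamma_{ir}$. Delete the last coordinate and keep the same symbols for the shortened vectors. We obtain

$$o_r=\sqrt Nc_r\beta_0+\xi_r+d_r.\tag{A.3}$$

**Step 3: the size of the remainder.** Condition on $G$, the $\zeta_t$ and the extra randomness. By (A4), each $e_r$ is then a function of $G'e_0,\dots,G'e_{r-1}$ and is orthogonal to $e_0,\dots,e_{r-1}$. Hence $G'E$ is a standard Gaussian matrix, and (F2) describes $\sqrt mH$.

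Let $K=T+1$ and $x=\{2K+2\log(6/\alpha)\}^{1/2}$. Since $\Lambda\ge2$, we have $x\le2\sqrt\Lambda$. By (F1), a chi variable with $k$ degrees of freedom has mean between $\sqrt k-1$ and $\sqrt k$. By Jensen's inequality, setting some entries of a Gaussian matrix to zero does not increase its expected norm. So (F1) gives, outside an event of probability $(2K+1)e^{-x^2/2}$,

$$\max_r|\chi_r-\sqrt N|\le\sqrt K+1+x,\qquad\|\Gamma\|\le2\sqrt K+x .$$

The same bounds, with $m$ in place of $N$, hold for the diagonal and off-diagonal parts of $\sqrt mH$. Let $\Omega$ be the event that all of them hold. Its complement has probability at most $(4K+2)e^{-K}\alpha/6\le\alpha$. On $\Omega$,

$$\|\operatorname{diag}(\chi_r)-\Gamma-\sqrt NI\|\le9\sqrt\Lambda,\qquad\|H-I\|\le\kappa\le\tfrac12 .$$

Thus $\|H^{-1}-I\|\le2\kappa$, and

$$\|[d_0,\dots,d_T]\|\le9\sqrt\Lambda+18\sqrt{\Lambda N/m}\le D.\tag{A.4}$$

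Also, $\|G'v\|/\sqrt m$ lies between $(1-\kappa)\|v\|$ and $(1+\kappa)\|v\|$ for every $v$ in the column span of $E$. Together with the first identity in (A.2), this proves (a).

**Step 4: the noise is exactly Gaussian.** Fix $t$ and define

$$\xi^{(t)}=s_t^{-1/2}\Big\{\sum_{r\le t}a_r\xi_r+\Big(s_t-\sum_{r\le t}a_r^2\Big)^{1/2}\zeta_t\Big\}.$$

The weight $a_r$ is a function of $G'$ and $b_1,\dots,b_r$, so it is $\mathcal G_{r-1}$-measurable. The vector $\zeta_t$ is independent of $y'$ and $(a_r,\xi_r)_{r\le t}$. Integrating it out gives, for $\lambda\in\mathbb R^p$,

$$\mathbb E\big[e^{\mathrm i\sqrt{s_t}\langle\lambda,\xi^{(t)}\rangle}\mid y'\big]=e^{-s_t\|\lambda\|^2/2}\;\mathbb E\Big[\prod_{r\le t}e^{\mathrm ia_r\langle\lambda,\xi_r\rangle+a_r^2\|\lambda\|^2/2}\;\Big|\;y'\Big].$$

Factor $r$ of the product has conditional mean one given $\mathcal G_{r-1}$. By (2.8), the partial products are bounded given $y'$. The last expectation therefore equals one, and $\xi^{(t)}\sim N(0,I_p)$ given $y'$.

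If $s_t\le S_t$, then (2.8) and (A.3) give

$$z_t=\beta_0+\xi^{(t)}/\sqrt{s_t}+s_t^{-1}\sum_{r\le t}a_rd_r .$$

Since $\sum_ra_r^2\le s_t$, the bound (A.4) proves (b).

**Step 5: the change of measure.** Given $y'$, put

$$h(v)=\mathbb E_\zeta f_{s_t}\big(\beta_0+(v+\sqrt\gamma\zeta)/\sqrt{s_t}\big),\qquad V_t=\sqrt{s_t}(z_t-\beta_0).$$

Then $\mathbb E[h(\xi^{(t)})\mid y']\le\varrho$. The event $\{\|V_t-\xi^{(t)}\|\le D\}$ contains $\Omega\cap\{s_t\le S_t\}$, and $\zeta$ is independent of $(y',V_t,\xi^{(t)})$. By Lemma A.2, the expectation in (c) is at most

$$\mathbb E\big[h(V_t)\mathbf 1\{\|V_t-\xi^{(t)}\|\le D\}\big]\le e^{D^2/(2\gamma)}\,\mathbb E\sqrt{h(\xi^{(t)})}\le e^{D^2/(2\gamma)}\sqrt\varrho .$$

This proves (c). ∎

## B Proof of Theorem 3.2

Take $C_1=10^5$, and recall that $\gamma=\epsilon/10\le1/20$. If $C_2$ is large enough, the condition on $n$ gives (A2) and

$$(1-3\gamma)n\le N\le(1-2\gamma)n,\qquad\kappa\le\gamma,\qquad D^2\le729\Lambda/\gamma,\qquad\ell\ge8\gamma^{-2}\log(2MT/\alpha).$$

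Here $\kappa$ and $D$ are as in Theorem 3.1, whose $\Lambda$ is at most the present one. Assumption (A3) holds because $S_0=Nm/\|y'\|^2$. Assumption (A4) holds with the validation blocks, the $\zeta_{t,i}$ and the random seeds of $\eta$ as the extra randomness.

Call iteration $t$ *active* if $\tau_*^2\le\hat\tau_t^2\le2\tau_0^2$. This is determined by $y'$. Call a candidate of iteration $t$ *good* if its prediction error is at most $(1-\epsilon)\hat\tau_t^2$.

**Step 1: some candidate is good.** Condition on $y'$ and fix an active $t$. Let $h(v)$ be the probability that a candidate is good when $z_t=\beta_0+v/\sqrt{s_t}$. This function has the form in Lemma A.2. Since $(1+\gamma)/s_t=\hat\tau_t^2/n$, assumption (A5) gives $\mathbb Eh(\xi)\ge\varrho$. The closed set $\{h\ge\varrho/2\}$ therefore has Gaussian measure at least $\varrho/2$.

By (F3), with probability at least $1-\alpha/T$, the vector $\xi^{(t)}$ lies within distance

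$$\sqrt{2\log(2/\varrho)}+\sqrt{2\log(T/\alpha)}\le3\sqrt\Lambda$$

of this set. If in addition $\Omega$ holds and $s_t\le S_t$, then $V_t=\sqrt{s_t}(z_t-\beta_0)$ lies within $30\sqrt{\Lambda/\gamma}$ of it. Lemma A.2 then gives

$$h(V_t)\ge(\varrho/2)^2\exp(-900\Lambda/\gamma^2)\ge\exp(-902\Lambda/\gamma^2).\tag{B.1}$$

Given $y'$ and $z_t$, the $M$ candidates are independent, and $M\ge\exp(1000\Lambda/\gamma^2)$. So the probability that (B.1) holds and no candidate is good is at most $e^{-\Lambda}\le\alpha/T$.

Summing over $t$ shows the following. Outside an event of probability $2\alpha$, on $\Omega$, every active iteration with $s_t\le S_t$ has a good candidate.

Now suppose that $\varrho\ge1-\exp(-C_1\Lambda/\epsilon^2)$ and $M=1$. Apply Theorem 3.1(c), with $f_s$ the probability of a candidate that is not good at active levels, and $f_s=0$ at other levels. The failure probability of one iteration is at most

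$$\exp\{-500\Lambda/\gamma^2+365\Lambda/\gamma^2\}\le\alpha/T,$$

so the same conclusion holds.

**Step 2: selection.** The validation block of iteration $t$ is independent of its candidates. The mean squared validation error of a candidate $b$ is distributed as $\mathrm{PE}(b)\chi^2_\ell/\ell$. By (F4), outside an event of probability $2MTe^{-\ell\gamma^2/8}\le\alpha$, all these errors lie within a factor $1\pm\gamma$ of their means.

Whenever iteration $t$ has a good candidate, $B_{t+1}$ then contains a vector with prediction error at most

$$\frac{1+\gamma}{1-\gamma}(1-\epsilon)\hat\tau_t^2.\tag{B.2}$$

**Step 3: induction.** Work on the intersection of $\Omega$ with the events of Steps 1 and 2. It has probability at least $1-4\alpha$. By Theorem 3.1(a),

$$\hat\tau_0^2=\frac{(1+\gamma)n}{S_0}\le\frac{(1+\gamma)^3}{1-3\gamma}\,\tau_0^2\le2\tau_0^2 .$$

Extend the definitions of $s_t$ and $\hat\tau_t$ to all $t\ge0$, and let $t_*$ be the first $t$ with $\hat\tau_t<\tau_*$. Since $\hat\tau_t^2=\hat\tau_0^2(1+\gamma)^{-t}$ and $\log(1+\gamma)\ge\epsilon/11$, we have $t_*\le T$. All iterations before $t_*$ are active.

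We claim that $s_t\le S_t$ for all $t\le t_*$. Equality holds at $t=0$. Suppose the claim holds at some $t<t_*$. Then (B.2) and Theorem 3.1(a) give

$$\frac{S_{t+1}}{s_{t+1}}\ge\frac Nn\cdot\frac{1-\gamma}{(1+\gamma)^5(1-\epsilon)}\ge\frac{1-9\gamma}{1-10\gamma}\ge1,$$

which proves the claim.

Finally, $S_T\ge S_{t_*}\ge s_{t_*}$. One more use of Theorem 3.1(a) gives

$$\mathrm{PE}(\hat\beta)\le\frac N{(1-\gamma)^2s_{t_*}}\le\frac{1-2\gamma}{(1+\gamma)(1-\gamma)^2}\,\hat\tau_{t_*}^2\le\tau_*^2 .$$

∎

## C Proof of Theorem 3.3

Put $r_\circ=\bar r(\tau_\circ)$ and $g=1/r_\circ-\delta/\tau_\circ^2>0$. By hypothesis,

$$r_\circ\Big(g+\frac\delta{\sigma^2+r_\circ}\Big)<r_\circ\Big(g+\frac\delta{\tau_\circ^2}\Big)=1 .$$

Choose $g'>g$ such that the left side is still below one with $g'$ in place of $g$. Draw $\beta_0\sim N(0,I_p/(g'p))$. With $x=\delta/\tau^2$, define

$$\eta_0(z,\tau)=\frac{xz}{g+x},\qquad \eta(z,\tau)=\begin{cases}\beta_0,&\text{if }\|\eta_0(z,\tau)-\beta_0\|^2\le r_\circ,\\ \eta_0(z,\tau),&\text{otherwise.}\end{cases}$$

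**Part (a).** With probability tending to one, $\|\beta_0\|^2\le1/g$. The event $\{\|\xi\|^2\le p,\ \langle\beta_0,\xi\rangle\ge0\}$ has probability at least $1/4$. On it, for $z=\beta_0+\tau\xi/\sqrt n$,

$$\|\eta_0(z,\tau)-\beta_0\|^2=\frac{\|\sqrt{x/p}\,\xi-g\beta_0\|^2}{(g+x)^2}\le\frac1{g+x}.$$

If $\tau\ge\tau_\circ$, the monotonicity assumption makes this at most $\bar r(\tau)$. If $\tau<\tau_\circ$, it is at most $r_\circ$, so $\eta$ returns $\beta_0$.

**Part (b).** Let $(X,y)$ now denote all $n$ samples. Given them, $\beta_0$ is Gaussian with covariance

$$V=(g'pI+X^\top X/\sigma^2)^{-1}.$$

By the theorem of Marchenko and Pastur (1967), $\operatorname{tr}V$ converges in probability to the positive root $r_\infty$ of

$$r\Big(g'+\frac{\delta}{\sigma^2+r}\Big)=1.$$

The left side is increasing in $r$, so $r_\infty>r_\circ$ by the choice of $g'$. Also, $\operatorname{tr}V^2\le1/(g'^2p)$.

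Among balls of a given radius, the ball centered at the mean has the largest Gaussian probability (Anderson, 1955). By (F4), there is then a $c>0$ such that, with probability tending to one,

$$\sup_{b\in\mathbb R^p}\mathbb P\big\{\|b-\beta_0\|^2\le r_\circ\mid X,y\big\}\le e^{-2cp}.\tag{C.1}$$

Run the algorithm with $\eta_0$ in place of $\eta$. Its queries, their answers and its output then depend only on $(X,y)$ and its own randomness. By (C.1) and a union bound, with probability tending to one, none of these answers is within squared distance $r_\circ$ of $\beta_0$, and neither is the output.

On that event the run with $\eta$ is identical to the run with $\eta_0$. Its prediction error therefore exceeds $\sigma^2+r_\circ>\tau_\circ^2$. ∎

## D Proofs for Section 4

**Proof of Corollary 4.1.** Fix $\tau^2\in[\tau_*^2,2\tau_0^2]$, and let $z$ follow (2.2). The vectors in (2.10) are independent, with mean $\beta_0$. Their coordinate variances are $(1+\epsilon)\tau^2/n$ and

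$$\nu^2=(1+1/\epsilon)\tau^2/n\le2\tau^2/(\epsilon n).$$

Let $f^*$ minimize the risk at level $\tau\sqrt{1+\epsilon}$, and let $b^*$ be its output on $z^{(1)}$. Then $\mathbb E\,\mathrm{PE}(b^*)\le(1-4\epsilon)\tau^2$. By Markov's inequality, $\mathrm{PE}(b^*)\le(1-3\epsilon)\tau^2$ with probability at least $\epsilon$.

Put $\lambda=\{2\log(2|\mathcal F|)\}^{1/2}$. Given $z^{(1)}$, a union bound shows that, with probability at least $1/2$, every output $b$ of the library satisfies

$$\langle z^{(2)}-\beta_0,\,b-b^*\rangle\le\nu\lambda\|b-b^*\| .$$

The selected output $\hat b$ is at least as close to $z^{(2)}$ as $b^*$ is. Hence

$$\mathrm{PE}(\hat b)-\mathrm{PE}(b^*)\le2\nu\lambda\|\hat b-b^*\|\le2\nu\lambda\Big(\sqrt{\mathrm{PE}(\hat b)}+\sqrt{\mathrm{PE}(b^*)}\Big).$$

The bound on $|\mathcal F|$ gives $2\nu\lambda\le\epsilon\tau/2$. So, with probability at least $\epsilon/2$,

$$\sqrt{\mathrm{PE}(\hat b)}\le\big(\sqrt{1-3\epsilon}+\epsilon/2\big)\tau\le(1-\epsilon)\tau .$$

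This implies (A5). ∎

**Proof of Corollary 4.2.** Let $\psi$ be soft thresholding at $w$, and let $Z\sim N(0,1)$. The function $\rho(\mu)=\mathbb E\{c\psi(\mu+Z)-\mu\}^2$ is even. For $\mu\ge0$ we have $0\le\mathbb E\psi(\mu+Z)\le\mu$, and so

$$\tfrac12\rho'(\mu)=\mu\big\{1-c\,\mathbb P(|\mu+Z|>w)\big\}-c(1-c)\,\mathbb E\psi(\mu+Z)\ge\mu(1-c)^2\ge0 .$$

Writing $\rho_j$ for this function at threshold $w_j$, we have

$$r_{f_{w,c}}(\tau)/\tau^2=n^{-1}\sum_j\rho_j(\sqrt n\beta_{0j}/\tau).$$

It follows that $\{\sigma^2+r_{f_{w,c}}(\tau)\}/\tau^2$ is strictly decreasing in $\tau$. In particular, the fixed point is unique.

The location model at $(\tau^2,n)$ is the same as at $((1-5\epsilon)\tau^2,(1-5\epsilon)n)$, and so are the thresholds in (2.9). For the minimizing rule in (a), the ratio above therefore equals $1-5\epsilon$ at $\tau_*$ and is smaller for $\tau>\tau_*$. Corollary 4.1 gives (a).

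For (b), take $c=1$. Then $\rho(\mu)\le\rho(\infty)=1+w^2$. With $\phi$ the standard normal density,

$$\rho(0)=2\int_0^\infty x^2\phi(x+w)\,dx\le e^{-w^2/2}.$$

Hence $r_{f_{w,1}}(\tau)\le\mathfrak M\tau^2/n$, and Corollary 4.1 applies again. ∎

**Proof of Corollary 4.3.** Enumerate the compactly supported piecewise multilinear functions on $\mathbb R^{d+1}$ with rational grids and rational values as $\varphi_1,\varphi_2,\dots$. They are bounded and Lipschitz, and they are dense in $L^2$ of every probability measure. Let $\mathcal F$ consist of the rules

$$f_k(z)_j=\varphi_k(u_j,\sqrt nz_j)/\sqrt n,\qquad k\le p.$$

Use $\epsilon=\alpha=(\log p)^{-1/5}$, $\varrho=\epsilon/2$ and $T=\lceil\epsilon^{-2}\rceil$. Then $M=p^{o(1)}$. The size conditions of Theorem 3.2 and Corollary 4.1 hold for large $p$, because $\tau_0$ is bounded.

For fixed $k$, the risk $r_{f_k}(\tau)$ converges to

$$r_k(\tau)=\delta^{-1}\mathbb E\{\varphi_k(U,\mathsf B+\tau Z)-\mathsf B\}^2 .$$

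By equicontinuity, the convergence is uniform on compact sets. By density, $\inf_kr_k(\tau)=\mathrm{mmse}(\tau)/\delta$.

Fix $\tau_*>\tau_{\rm Bayes}$. For each $\tau\ge\tau_*$, some $k$ satisfies $\sigma^2+r_k(\tau)<\tau^2$, and this inequality persists in a neighborhood of $\tau$. By compactness, finitely many $k$ give a uniform gap on any bounded interval of such $\tau$. The hypothesis of Corollary 4.1 therefore holds for large $p$, and $\mathbb P\{\mathrm{PE}(\hat\beta)\le\tau_*^2\}\to1$. Since $\tau_*>\tau_{\rm Bayes}$ was arbitrary, the claim follows. ∎
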